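\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{nosep,label=\rm(\roman*)}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\Tr}{Tr}
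\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Waring's problem over totally real fields]{On Waring's problem over totally real number fields of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Waring's problem for algebraic integers when the number field varies. Let $K$ be totally real of degree $d$ and discriminant $\Delta$, and let $s>\max\{2^{k},8k^{5}\}$. We show that a totally positive element of the ring generated by the $k$-th powers of integers of $K$ is a sum of $s$ such powers once its norm exceeds $C^{d}\Delta^{k+O_{k}(1/s)}$, where $C$ depends only on $k$ and $s$. The exponent $k$ is best possible. It follows that the Waring number of $K$ is bounded in terms of $k$ and the root discriminant alone. In particular, the Hilbert--Waring theorem holds in the ring of integers of every totally real class field tower.
\end{abstract}
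\maketitle

\section{Introduction}

Hilbert \cite{Hilbert} proved that for each $k\ge 2$, every positive integer is a sum of a bounded number of $k$-th powers. Siegel \cite{Siegel44,Siegel45} extended this theorem to the integers of a number field $K$ by means of the circle method. He showed that a totally positive integer of large norm is a sum of boundedly many $k$-th powers, provided that it lies in the ring generated by the $k$-th powers. His number of summands grows with the degree of $K$, and he asked whether it can be made independent of the field. Birch \cite{Birch61} proved that $2^{k}+1$ summands suffice subject to local conditions, and the local problem was solved uniformly by Ramanujam \cite{Ramanujam} and Birch \cite{Birch64}. Together, these results answer Siegel's question for integers of large norm. For further work on the number of summands, see \cite{Davidson99,Tatuzawa,Wooley} and the recent preprint \cite{Davidson26}.

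As far as we know, the field is fixed in all of this work, and the meaning of ``large norm'' depends on it in an unspecified way. This leaves two problems of uniformity. First, how large must the norm be in terms of $K$? Second, which invariants of $K$ control the number of summands needed for \emph{all} sums of $k$-th powers? For sums of squares, Scharlau \cite{Scharlau} showed that this number is unbounded over totally real fields, and Kala and Yatsyna \cite{KY21} bounded it in terms of the degree. They also proved that for given $m$ and $d$, only finitely many totally real fields of degree $d$ have the property that all totally positive multiples of $m$ are sums of squares \cite{KY23}.

In this paper, we answer the first question for every $k$, with the best possible exponent of the discriminant in the limit of many summands (Theorems \ref{thm:main} and \ref{thm:sharp}(i)). For the second, we show that the root discriminant suffices, whatever the degree (Theorem \ref{thm:g}).

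Our method is a version of the circle method in which every estimate loses at most a factor $C^{d}$, where $d=[K:\QQ]$, and every saving is a power of a norm. Both requirements matter, because a loss such as $(\log d)^{d}$, or a saving at only one real place, is of no use when the root discriminant stays bounded. We meet them by using smooth weights, by measuring rational approximations with a product over all places, and by never choosing an integral basis. The sharp exponent comes from an arithmetic form of Clifford's theorem on special divisors.

\medskip
\noindent\textbf{General settings.}

Let $K$ be a totally real number field of degree $d$, with ring of integers $\OO$, different $\fd$, discriminant $\Delta$ and root discriminant $\delta=\Delta^{1/d}$. All ideals are non-zero. We regard $K$ as a subring of $\RR^{d}$ through its real embeddings. Products, quotients, powers, absolute values, maxima and inequalities in $\RR^{d}$ are taken coordinatewise. Thus $|x|$ is a vector, and $x>0$ means that $x$ is totally positive. For $x\in\RR^{d}$, we put
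\[
Nx=\prod_{i}x_{i},\qquad \Tr x=\sum_{i}x_{i},\qquad e(x)=\exp(2\pi\sqrt{-1}\,\Tr x).
\]
A fractional ideal $\fa$ is a lattice of covolume $N\fa\sqrt{\Delta}$, and its dual lattice is $\fa^{*}=\fa^{-1}\fd^{-1}$.

We denote by $J_{k}$ the subring of $\OO$ generated by the $k$-th powers. The $(k-1)$-st difference of $x^{k}$ is $k!\,x$ plus a rational integer, so $k!\,\OO\subseteq J_{k}$.

\begin{defn}
The \emph{Waring number} $g_{K}(k)$ is the least $g\le\infty$ such that every sum of $k$-th powers of totally positive integers of $K$ is a sum of at most $g$ such powers. We use the same definition for totally real algebraic fields of infinite degree.
\end{defn}

\begin{thm}\label{thm:main}
Let $k\ge 2$ and $s>\max\{2^{k},8k^{5}\}$ be integers, and put
\begin{equation}\label{eq:eps}
A=32^{k},\qquad \varepsilon=\frac{10k^{2}A}{s-2^{k}}.
\end{equation}
There is an effectively computable constant $C=C(k,s)$ with the following property. For every totally real number field $K$, every totally positive $\nu\in J_{k}$ with
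\begin{equation}\label{eq:threshold}
N\nu\ge C^{d}\Delta^{k+\varepsilon}
\end{equation}
is a sum of $s$ $k$-th powers of totally positive integers of $K$.
\end{thm}

In fact, we obtain an asymptotic formula in the range \eqref{eq:threshold}; see Theorem \ref{thm:asymptotic}. By Minkowski's bound, $2\Delta\ge 2^{d}$. Hence the right side of \eqref{eq:threshold} is at most a power of $2\Delta$ whose exponent does not depend on $d$.

\begin{thm}\label{thm:g}
Let $k\ge 2$ and $\kappa>k$. There is a constant $C=C(k,\kappa)$ such that
\[
g_{K}(k)\le C\delta^{\kappa}
\]
for every totally real number field $K$.
\end{thm}

The root discriminant does not change in an unramified extension, and there are totally real fields with an infinite totally real class field tower \cite{GS,Martinet}. So the next corollary applies to fields of infinite degree.

\begin{cor}\label{cor:tower}
Let $E$ be a totally real algebraic field whose subfields of finite degree have bounded root discriminant, and let $k\ge 2$. Then
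\begin{enumerate}
\item $g_{E}(k)$ is finite.
\item There is a positive integer $m$ such that every totally positive element of $m\OO_{E}$ is a sum of $\max\{2^{k},8k^{5}\}+1$ $k$-th powers of totally positive integers of $E$.
\end{enumerate}
\end{cor}

The exponent $k$ in \eqref{eq:threshold} cannot be lowered, however many summands are allowed. Also, a power of $\delta$ is needed in Theorem \ref{thm:g}.

\begin{thm}\label{thm:sharp}
\leavevmode
\begin{enumerate}
\item Let $k\ge 2$ and let $d$ be even. There are $c=c(k,d)>0$ and infinitely many totally real fields of degree $d$ containing a totally positive $\nu\in J_{k}$ with $N\nu\ge c\Delta^{k}$ that is not a sum of $k$-th powers of totally positive integers.
\item Let $k\ge 3$. There are $c=c(k)>0$ and totally real fields with $\delta$ arbitrarily large such that $g_{K}(k)\ge c\,\delta/(\log\delta)^{3}$.
\end{enumerate}
\end{thm}

\begin{re}
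(i) For even $k$, one may allow $k$-th powers of arbitrary integers in the definition of $g_{K}(k)$. Theorem \ref{thm:g} holds for this variant with the same proof.

(ii) The second of our two questions arises only for totally real fields. If a number field has a complex place, then Minkowski's theorem gives an integral square $x$ that is very large at this place and very small at all other infinite places. For a given totally positive $\nu$, the integer $\nu-x^{k}$ is then totally positive and of large norm, so the theorems of Birch and Ramanujam apply to it.

(iii) We do not know whether $\varepsilon$ can be removed from \eqref{eq:threshold} for some fixed $s$. For $k\ge3$, the infimum of the admissible exponents in Theorem \ref{thm:g} lies between $1$ and $k$, and we do not determine it.
\end{re}

In Section \ref{sec:boxes}, we count points of ideals in boxes. Section \ref{sec:weyl} contains versions of Weyl's inequality and Hua's lemma that are uniform in $K$. The major arcs and the singular series are treated in Section \ref{sec:major}. The results stated above are proved in Section \ref{sec:proofs}.

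\medskip
\noindent\textbf{Conventions on constants.}

We fix $k$, $s$, $A$ and $\varepsilon$ as in Theorem \ref{thm:main}. We also fix, once and for all, a smooth function $w:\RR\to[0,1]$ that is positive on $(0,1)$ and zero elsewhere. For $x\in\RR^{d}$, put $w(x)=\prod_{i}w(x_{i})$. Throughout the paper,
\[
Y\ll Y'\quad\text{and}\quad Y=O(Y')\qquad\text{mean that}\qquad |Y|\le C^{d}\,Y',
\]
where $C$ depends only on $k$, $s$ and any parameter shown as a subscript. A real number $W$ is called \emph{large} if $W\ge C_{0}^{d}$, where $C_{0}$ is sufficiently large in terms of $k$ and $s$. Thus, if $W$ is large and $Y'>0$, then $Y\ll Y'$ implies $|Y|<WY'$.

\section{Points of ideals in boxes}\label{sec:boxes}

For a fractional ideal $\fa$ and $T\in\RR^{d}$ with $T>0$, put
\[
n(\fa,T)=\#\{x\in\fa : |x|\le T\},\qquad V(\fa,T)=\frac{NT}{N\fa}.
\]
In the analogy between number fields and curves, $\log n$ corresponds to the dimension of a linear system, $\log V$ to its degree, and $\log\Delta$ to the degree of the canonical class (cf.\ \cite{GeerSchoof}).

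\begin{lem}\label{lem:box}
Write $V=V(\fa,T)$.
\begin{enumerate}
\item For real $\lambda\ge 1$, any translate of the box $\{|x|\le\lambda T\}$ contains at most $(2\lambda+1)^{d}\,n(\fa,T)$ points of $\fa$.
\item If $V<1$, then $n(\fa,T)=1$. In all cases, $n(\fa,T)\ll\max\{1,V\}$.
\item If $V\ge\Delta$, then $n(\fa,T)\ll V/\sqrt{\Delta}$.
\item If $V<1$, then $\sum_{0\ne x\in\fa}N(1+|x|/T)^{-3}\ll V$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Cut the translate into $\lceil 2\lambda\rceil^{d}$ boxes with sides at most $T$. Two points $x,x'$ of the same piece satisfy $|x-x'|\le T$.

(ii) The first assertion holds because $|Nx|\ge N\fa$ for $0\ne x\in\fa$. If $V\ge 1$, put $\lambda=2V^{1/d}$. Then $n(\fa,T/\lambda)=1$, so $n(\fa,T)\le 5^{d}V$ by (i).

(iii) Consider the Fej\'er kernel
\[
\phi(x)=\prod_{i}\Bigl(\frac{\sin(\pi x_{i}/2T_{i})}{\pi x_{i}/2T_{i}}\Bigr)^{2}.
\]
It is non-negative, it is at least $(4/\pi^{2})^{d}$ for $|x|\le T$, and its integral is $2^{d}NT$. Its Fourier transform is supported on $\{|\xi|\le 1/(2T)\}$. Since $V(\fa^{*},1/(2T))=2^{-d}\Delta/V<1$, this box contains no non-zero point of $\fa^{*}$. Poisson summation now gives $\sum_{x\in\fa}\phi(x)=2^{d}V/\sqrt{\Delta}$.

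(iv) Tile $\RR^{d}$ by boxes with sides $T$. By (ii), each tile contains at most one point of $\fa$. Hence $\sum_{x\in\fa}N(1+|x|/T)^{-2}\le(2\zeta(2))^{d}$. For $x\ne 0$, we also have $N(1+|x|/T)\ge|Nx|/NT\ge 1/V$.
\end{proof}

The next lemma treats the range between (ii) and (iii). It is a form of the arithmetic Clifford theorem, for which see \cite{GeerSchoof,Groenewegen}. We give a proof because we need the constant to be exponential in $d$.

\begin{lem}\label{lem:clifford}
Let $\eta>0$. If $V=V(\fa,T)$ satisfies $1\le V\le\Delta$, then
\[
n(\fa,T)\ll_{\eta}V^{1/2+\eta}.
\]
\end{lem}

\begin{proof}
Fix an integer $m\ge 2$ with $m^{\eta}\ge 25$. For $j\ge 0$, put
\[
T^{(j)}=\frac{m^{j}T}{2V^{1/d}},\qquad u_{j}=n(\fa,T^{(j)}),\qquad V_{j}=V(\fa,T^{(j)})=(m^{j}/2)^{d}.
\]
Then $u_{0}=1$. We claim that
\begin{equation}\label{eq:convex}
\frac{u_{i+1}}{u_{i}}\le 25^{d}\,\frac{u_{j+1}}{u_{j}}\qquad\text{for }0\le i\le j.
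\end{equation}
Among the points counted by $u_{i+1}$, choose a maximal subset $G$ in which no two distinct points satisfy $|x-x'|\le 2T^{(i)}$. By maximality and Lemma \ref{lem:box}(i), we have $u_{i+1}\le 5^{d}u_{i}\,\#G$. The sets
\[
m^{j-i}x+\{y\in\fa : |y|\le T^{(j)}\}\qquad(x\in G)
\]
are pairwise disjoint subsets of $\fa$, and they lie in the box $\{|z|\le 2T^{(j+1)}\}$. Hence $u_{j}\,\#G\le 5^{d}u_{j+1}$. This proves \eqref{eq:convex}.

Let $i_{1}$ and $i_{2}$ be the least indices with $V_{i_{1}}\ge V$ and $V_{i_{2}}\ge\Delta$. Then $1\le i_{1}\le i_{2}$, $V_{i_{1}}\le m^{d}V$ and $V_{i_{2}}\le m^{d}\Delta$. By \eqref{eq:convex}, the geometric mean of the first $i_{1}$ ratios $u_{i+1}/u_{i}$ is at most $25^{d}$ times the geometric mean of the first $i_{2}$ ratios. That is,
\[
u_{i_{1}}\le 25^{i_{1}d}\,u_{i_{2}}^{\,i_{1}/i_{2}}.
\]
Lemma \ref{lem:box}(iii) gives $u_{i_{2}}\ll V_{i_{2}}/\sqrt{\Delta}\ll_{\eta}m^{i_{2}d/2}$. Therefore
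\[
n(\fa,T)\le u_{i_{1}}\ll_{\eta}(25\sqrt{m})^{i_{1}d}\le(m^{i_{1}d})^{1/2+\eta}\ll_{\eta}V^{1/2+\eta}.\qedhere
\]
\end{proof}

Let $\DD=\{1,2,4,8,\ldots\}^{d}$. With $\fq$ running through the integral ideals, we have
\begin{equation}\label{eq:zeta}
\sum_{\fq}(N\fq)^{-2}\le\zeta(2)^{d},\qquad\sum_{b\in\DD}(Nb)^{-\theta}=(1-2^{-\theta})^{-d}\quad(\theta>0).
\end{equation}

\begin{lem}\label{lem:divisor}
\leavevmode
\begin{enumerate}
\item The number of pairs $(\fq,b)$, with $\fq$ an integral ideal, $b\in\DD$ and $N\fq\,Nb\le Y$, is $\ll Y^{2}$.
\item Let $\theta>0$, $0\ne z\in\OO$ and $T>0$. The number of $h\in\OO$ that divide $z$ and satisfy $|h|\le T$ is $\ll_{\theta}(|Nz|\,NT)^{\theta}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The number is at most $Y^{2}\sum_{\fq,b}(N\fq\,Nb)^{-2}$. Apply \eqref{eq:zeta}.

(ii) For a prime ideal $\fp$ and $\ell\ge 0$, the ratio $(\ell+1)/(N\fp)^{\ell\theta}$ is bounded in terms of $\theta$. It is at most $1$ if $N\fp\ge 2^{1/\theta}$, and at most $2^{1/\theta}d$ prime ideals have smaller norm. So $z\OO$ has $\ll_{\theta}|Nz|^{\theta}$ ideal divisors.

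Fix one such divisor $\fa$. If $h\OO=\fa$ and $|h|\le T$, then $T/(2b)<|h|\le T/b$ for some $b\in\DD$. This forces $Nb\le NT$ and $V(\fa,T/b)<2^{d}$. By \eqref{eq:zeta}, there are $\ll_{\theta}(NT)^{\theta}$ such $b$. By Lemma \ref{lem:box}(ii), each of them accounts for $\ll 1$ elements $h$.
\end{proof}

\section{Weyl sums over totally real fields}\label{sec:weyl}

Throughout this section and the next, $X\in\RR^{d}$ is a vector with $X>0$. We put
\[
P=NX,\qquad M=\frac{P}{\sqrt{\Delta}},\qquad\Lambda=\frac{P}{\Delta},
\]
and we assume that
\begin{equation}\label{eq:standing}
\Lambda\ge\Delta^{\varepsilon/k}.
\end{equation}
In particular, $P\ge\Delta\ge1$, and so $n(\OO,X)\ll M$ by Lemma \ref{lem:box}(iii). Let $\TT=\RR^{d}/\fd^{-1}$, with Haar measure $d\alpha$ of total mass one. For $\alpha\in\TT$, define
\[
f(\alpha)=\sum_{x\in\OO}w(x/X)\,e(\alpha x^{k}).
\]
Then $f(\alpha)\ll M$.

For $\gamma\in K/\fd^{-1}$, let $\fq_{\gamma}=\{h\in\OO : h\gamma\in\fd^{-1}\}$. For $t\in\RR^{d}$, define the \emph{height}
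\[
H(\gamma,t)=N\fq_{\gamma}\cdot N(\max\{1,|t|\}).
\]
The major arcs of level $Q$ are
\[
\fM(Q)=\{\gamma+t/X^{k} : H(\gamma,t)\le Q\}\subseteq\TT.
\]

\begin{thm}\label{thm:weyl}
Suppose that $W$ is large and $W^{A}\le\Lambda$. If $|f(\alpha)|\ge M/W$, then $\alpha\in\fM(W^{A})$.
\end{thm}

\begin{thm}\label{thm:hua}
For $1\le j\le k$ and $\theta>0$, we have
\[
\int_{\TT}|f(\alpha)|^{2^{j}}\,d\alpha\ll_{\theta}M^{2^{j}-j}P^{\theta}.
\]
\end{thm}

Over $\QQ$, Theorem \ref{thm:weyl} can be deduced from Weyl differencing and a classical lemma of Vinogradov: if $h\alpha$ is very close to an integer for many $h$, then $\alpha$ is very close to a rational number with small denominator (cf.\ \cite[\S\S3--4]{GreenTao}). We follow this plan. The main step is Lemma \ref{lem:linear}, which is a version of Vinogradov's lemma valid in the whole range \eqref{eq:standing}.

For $r\ge 1$, $\alpha\in\RR^{d}$, a fractional ideal $\fb$ and a vector $Z>0$, let $E_{r}(\alpha;\fb,Z)$ be the set of $(h_{1},\ldots,h_{r})\in\OO^{r}$ such that $|h_{i}|\le X$ for all $i$ and
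\[
|h_{1}\cdots h_{r}\alpha-a|\le Z\quad\text{for some }a\in\fb.
\]

\begin{lem}\label{lem:linear}
Suppose that $W$ is large, $W^{5}\le\Lambda$, $V(\fb,Z)\le W/\Lambda$ and $\#E_{1}(\alpha;\fb,Z)\ge M/W$. Then there are an integral ideal $\fq$, a vector $b\in\DD$ and $\gamma\in\fb\fq^{-1}$ such that
\[
N\fq\,Nb\le W^{3}\quad\text{and}\quad|\alpha-\gamma|\le bZ/X.
\]
\end{lem}

\begin{proof}
Let $\mathcal{S}$ be the set of pairs $(h,a)\in\OO\times\fb$ with $|h|\le X$ and $|h\alpha-a|\le Z$. Since $M/W>1$, there is $(h_{0},a_{0})\in\mathcal{S}$ with $h_{0}\ne 0$. Put
\begin{gather*}
\gamma=a_{0}/h_{0},\qquad\fq=\{h\in\OO : h\gamma\in\fb\},\\
c=\max\{1,X|\alpha-\gamma|/Z\},\qquad Y=N\fq\,Nc.
\end{gather*}
Then $\gamma\in\fb\fq^{-1}$ and $|\alpha-\gamma|\le cZ/X$. It suffices to prove that $Y\ll W^{2}$, for then we obtain $b$ by rounding the coordinates of $c$ up to powers of $2$.

Consider the map $(h,a)\mapsto a-h\gamma$ on $\mathcal{S}$. Its values lie in $\fb\fq^{-1}$ and satisfy
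\[
|a-h\gamma|\le Z+X|\alpha-\gamma|\le 2cZ.
\]
Suppose that $(h,a)$ and $(h',a')$ have the same image. Then $h-h'\in\fq$, $|h-h'|\le 2X$ and $|(h-h')(\alpha-\gamma)|\le 2Z$. Hence $|h-h'|\le 2X/c$. By Lemma \ref{lem:box}(i), it follows that
\begin{equation}\label{eq:fibre}
M/W\le\#\mathcal{S}\ll n(\fq,X/c)\;n(\fb\fq^{-1},cZ).
\end{equation}
The two volumes here are
\[
V_{1}=V(\fq,X/c)=\frac{P}{Y},\qquad V_{2}=V(\fb\fq^{-1},cZ)=Y\,V(\fb,Z)\le\frac{W\Delta}{V_{1}}.
\]
Note that $h_{0}\in\fq$ and $|h_{0}|\le X/c$. Thus $V_{1}\ge 1$ by Lemma \ref{lem:box}(ii).

Assume that $V_{1}\le\Delta$, and let $\eta=\varepsilon/(2k)$. By Lemma \ref{lem:clifford}, the first factor on the right of \eqref{eq:fibre} is $\ll V_{1}^{1/2+\eta}$. Let $T$ be the positive scalar multiple of $cZ$ with $V(\fb\fq^{-1},T)=\Delta/V_{1}$. This value lies in $[1,\Delta]$, and $cZ\le W^{1/d}T$. By Lemmas \ref{lem:box}(i) and \ref{lem:clifford}, the second factor is $\ll W(\Delta/V_{1})^{1/2+\eta}$. Since $M=\Lambda\sqrt{\Delta}$, we deduce from \eqref{eq:fibre} and \eqref{eq:standing} that
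\[
\Lambda\ll W^{2}\Delta^{\eta}\le W^{2}\Lambda^{1/2}.
\]
So $\Lambda\ll W^{4}$, which contradicts $W^{5}\le\Lambda$ because $W$ is large.

Hence $V_{1}>\Delta$, and so $V_{2}\le W$. Now \eqref{eq:fibre} and Lemma \ref{lem:box}(ii), (iii) give
\[
M/W\ll\frac{V_{1}}{\sqrt{\Delta}}\,W=\frac{MW}{Y}.
\]
Thus $Y\ll W^{2}$.
\end{proof}

\begin{lem}\label{lem:multilinear}
Let $1\le r\le k-1$. Suppose that $W$ is large, $W^{16^{r}}\le\Lambda$, $V(\fb,Z)\le W/\Lambda$ and $\#E_{r}(\alpha;\fb,Z)\ge M^{r}/W$. Then there are an integral ideal $\fq$, a vector $b\in\DD$ and $\gamma\in\fb\fq^{-1}$ such that
\[
N\fq\,Nb\le W^{16^{r}}\quad\text{and}\quad|\alpha-\gamma|\le bZ/X^{r}.
\]
\end{lem}

\begin{proof}
We use induction on $r$. The case $r=1$ follows from Lemma \ref{lem:linear}. Let $r\ge 2$. Call $(h_{1},\ldots,h_{r-1})$ \emph{rich} if it extends to at least $M/W^{2}$ elements of $E_{r}(\alpha;\fb,Z)$. There are at least $M^{r-1}/W^{2}$ rich tuples. Indeed, otherwise $n(\OO,X)\ll M$ would give $\#E_{r}(\alpha;\fb,Z)\ll M^{r}/W^{2}$.

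For each rich tuple, apply Lemma \ref{lem:linear} to $h_{1}\cdots h_{r-1}\alpha$, with $W^{2}$ in place of $W$. We obtain a pair $(\fq',b')$ with $N\fq'\,Nb'\le W^{6}$ such that the tuple belongs to $E_{r-1}(\alpha;\fb',Z')$, where
\[
\fb'=\fb\fq'^{-1},\qquad Z'=b'Z/X.
\]
By Lemma \ref{lem:divisor}(i), at most $W^{13}$ pairs $(\fq',b')$ can occur. So for one of them we have $\#E_{r-1}(\alpha;\fb',Z')\ge M^{r-1}/W^{15}$. Also,
\[
V(\fb',Z')=\frac{N\fq'\,Nb'}{P}\,V(\fb,Z)\le\frac{W^{7}}{\Lambda}.
\]
Apply the inductive hypothesis with $W^{15}$ in place of $W$. It gives $\fq''$, $b''$ and $\gamma\in\fb'\fq''^{-1}$ with
\[
N\fq''\,Nb''\le W^{15\cdot 16^{r-1}},\qquad|\alpha-\gamma|\le b''Z'/X^{r-1}.
\]
Take $\fq=\fq'\fq''$ and $b=b'b''$, and note that $15\cdot 16^{r-1}+6\le 16^{r}$.
\end{proof}

We next recall Weyl differencing (cf.\ \cite[Lemma 2.3]{Vaughan}). Let $1\le j\le k-1$. Below, $\bh=(h_{1},\ldots,h_{j})$ runs through the tuples in $\OO^{j}$ with all $|h_{i}|\le X$. Put
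\[
w_{\bh}(y)=\prod_{I\subseteq\{1,\ldots,j\}}w\Bigl(y+\sum_{i\in I}h_{i}/X\Bigr),
\]
and let $\partial_{\bh}(x)$ be the iterated difference of $x^{k}$ with steps $h_{1},\ldots,h_{j}$. Thus
\begin{equation}\label{eq:difference}
\partial_{\bh}(x)=\frac{k!}{(k-j)!}\,h_{1}\cdots h_{j}\int_{[0,1]^{j}}(x+u_{1}h_{1}+\cdots+u_{j}h_{j})^{k-j}\,du.
\end{equation}
As a polynomial, this is $h_{1}\cdots h_{j}$ times an element of $\ZZ[x,h_{1},\ldots,h_{j}]$. Put
\[
f_{\bh}(\alpha)=\sum_{x\in\OO}w_{\bh}(x/X)\,e(\alpha\,\partial_{\bh}(x)).
\]
We have $|f|^{2}=\sum_{h}f_{(h)}$ and $|f_{\bh}|^{2}=\sum_{h}f_{(\bh,h)}$, where $h\in\OO$ and $|h|\le X$. By induction and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:weyl}
|f(\alpha)|^{2^{j}}\le n(\OO,X)^{2^{j}-j-1}\sum_{\bh}f_{\bh}(\alpha),
\end{equation}
the sum on the right being real and non-negative.

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
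Lift $\alpha$ to $\RR^{d}$ and take $j=k-1$. Then $\alpha\,\partial_{\bh}(x)$ is $\xi_{\bh}x$ plus a term independent of $x$, where $\xi_{\bh}=k!\,h_{1}\cdots h_{k-1}\alpha$. The function $w_{\bh}$ is a product of $d$ functions of one variable. Each of them is supported on $[0,1]$, and its derivatives of order at most $3$ are bounded in terms of $k$. So Poisson summation gives
\[
f_{\bh}(\alpha)\ll M\sum_{a\in\fd^{-1}}N(1+X|\xi_{\bh}-a|)^{-3}.
\]
For each $a$, let $b\in\DD$ be minimal with $|\xi_{\bh}-a|\le b/X$. Then $1+X|\xi_{\bh}-a|\ge b/2$. Also,
\begin{equation}\label{eq:dualvolume}
V(\fd^{-1},b/X)=Nb/\Lambda\le Nb.
\end{equation}
Hence, for given $\bh$ and $b$, there are $\ll Nb$ such elements $a$ by Lemma \ref{lem:box}(i), (ii). There are none unless $\bh$ lies in $E(b):=E_{k-1}(k!\,\alpha;\fd^{-1},b/X)$. Now \eqref{eq:weyl} and the hypothesis $|f(\alpha)|\ge M/W$ yield
\[
M^{k-1}W^{-2^{k-1}}\ll\sum_{b\in\DD}(Nb)^{-2}\,\#E(b).
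\]
Since $\sum_{b}(Nb)^{-1}=2^{d}$, there is $b\in\DD$ with
\[
\#E(b)\gg Nb\cdot M^{k-1}W^{-2^{k-1}}.
\]
On the other hand, $\#E(b)\ll M^{k-1}$. Put $W_{1}=W^{2^{k}}$. As $W$ is large, these two bounds give $Nb\le W_{1}$ and $\#E(b)\ge M^{k-1}/W_{1}$.

By \eqref{eq:dualvolume}, Lemma \ref{lem:multilinear} applies to $k!\,\alpha$, with $r=k-1$ and with $W_{1}$ in place of $W$. We obtain $\fq$, $b'$ and $\gamma'\in\fd^{-1}\fq^{-1}$ such that
\[
N\fq\,Nb'\le W_{1}^{16^{k-1}},\qquad|k!\,\alpha-\gamma'|\le bb'/X^{k}.
\]
Put $\gamma=\gamma'/k!$ and $t=X^{k}(\alpha-\gamma)$. Then $\fq_{\gamma}\supseteq k!\,\fq$ and $\max\{1,|t|\}\le bb'$. Therefore
\[
H(\gamma,t)\le(k!)^{d}\,N\fq\,Nb'\,Nb\le W_{1}^{16^{k-1}+2}\le W_{1}^{16^{k}}=W^{A}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hua}]
We follow Hua's induction (cf.\ \cite[Lemma 2.5]{Vaughan}). Denote the integral by $L_{j}$. Totally positive numbers with the same $k$-th power are equal, so $L_{1}\le n(\OO,X)\ll M$.

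Let $1\le j\le k-1$, and write
\[
\sum_{\bh}f_{\bh}(\alpha)=\sum_{z\in\OO}c(z)e(\alpha z),\qquad|f(\alpha)|^{2^{j}}=\sum_{z\in\OO}c'(z)e(-\alpha z).
\]
All coefficients are non-negative. We have $c'(0)=L_{j}$ and $\sum_{z}c'(z)=f(0)^{2^{j}}\ll M^{2^{j}}$. Moreover, $c(z)$ is at most the number of $(\bh,x)$ with $w_{\bh}(x/X)\ne 0$ and $\partial_{\bh}(x)=z$. For such $(\bh,x)$, convexity shows that $0<x+\sum_{i}u_{i}h_{i}<X$ for all $u\in[0,1]^{j}$. So, by \eqref{eq:difference}, we have $|z|\le k!\,X^{k}$, and $z=0$ only if some $h_{i}=0$. In particular, $c(0)\ll M^{j}$.

If $z\ne 0$, then every $h_{i}$ divides $z$, and there are at most $k$ values of $x$ for each $\bh$. Since $|Nz|\ll P^{k}$, Lemma \ref{lem:divisor}(ii), applied with a smaller exponent, gives $c(z)\ll_{\theta}P^{\theta}$. Multiplying \eqref{eq:weyl} by $|f(\alpha)|^{2^{j}}$ and integrating, we get
\[
L_{j+1}\ll M^{2^{j}-j-1}\sum_{z}c(z)c'(z)\ll_{\theta}M^{2^{j}-j-1}\bigl(M^{j}L_{j}+P^{\theta}M^{2^{j}}\bigr).
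\]
Hence the bound for $L_{j}$ implies the bound for $L_{j+1}$.
\end{proof}

\section{Major arcs and local densities}\label{sec:major}

In this section, $\nu\in\OO$ is totally positive and $X=\nu^{1/k}$. We keep the assumption \eqref{eq:standing}. For $\gamma\in K/\fd^{-1}$ and $t\in\RR^{d}$, put
\[
S(\gamma)=\frac{1}{N\fq_{\gamma}}\sum_{x\in\OO/\fq_{\gamma}}e(\gamma x^{k}),\qquad I(t)=\int_{\RR^{d}}w(y)e(ty^{k})\,dy.
\]
Define $\rho(u)=k^{-1}u^{1/k-1}w(u^{1/k})$ for real $u>0$, and $\rho(u)=0$ for $u\le 0$. Since $w$ vanishes to infinite order at $0$, the function $\rho$ is continuously differentiable. It is positive on $(0,1)$ and zero elsewhere. Let $\rho^{*s}$ be its $s$-fold convolution, and put
\[
\fS(\nu)=\sum_{\gamma\in K/\fd^{-1}}S(\gamma)^{s}e(-\gamma\nu),\qquad\fI=\rho^{*s}(1),\qquad U=\frac{P^{k}}{\sqrt{\Delta}}.
\]
Thus $\fI$ is a positive number depending only on $k$ and $s$.

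\begin{thm}\label{thm:major}
The series $\fS(\nu)$ converges absolutely. If $\Lambda$ is large and $Q=\Lambda^{1/5}$, then
\[
\int_{\fM(Q)}f(\alpha)^{s}e(-\alpha\nu)\,d\alpha=\frac{M^{s}}{U}\Bigl(\fS(\nu)\,\fI^{d}+O(Q^{-1})\Bigr).
\]
\end{thm}

\begin{thm}\label{thm:series}
If $\nu\in J_{k}$, then $\fS(\nu)$ is real and $\fS(\nu)\gg 1$.
\end{thm}

The group $K/\fd^{-1}$ is the direct sum of its $\fp$-primary parts. By the Chinese remainder theorem, $S(\gamma+\gamma')=S(\gamma)S(\gamma')$ when $\fq_{\gamma}$ and $\fq_{\gamma'}$ are coprime. We call a prime ideal \emph{small} if it lies over a rational prime $p\le k^{3}$. There are at most $k^{3}d$ small prime ideals, and they include all those dividing $k$.

\begin{lem}\label{lem:gauss}
\leavevmode
\begin{enumerate}
\item If $\fq_{\gamma}=\fp^{\ell}$ with $\ell\ge 1$, then $|S(\gamma)|\le c_{\fp}(N\fp)^{-\ell/(3k)}$, where $c_{\fp}=k(N\fp)^{\ord_{\fp}k}$ if $\fp$ is small, and $c_{\fp}=1$ otherwise.
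\item For all $\gamma$ and $t$, we have $S(\gamma)\ll(N\fq_{\gamma})^{-1/(3k)}$ and $I(t)\ll N(\max\{1,|t|\})^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $\ell=1$, then $x\mapsto e(\gamma x)$ is a non-trivial character of $\OO/\fp$. The usual evaluation in terms of Gauss sums gives $|S(\gamma)|\le(k-1)(N\fp)^{-1/2}$. This suffices for small $\fp$. For the other $\fp$, it gives $|S(\gamma)|\le(N\fp)^{-1/6}$, which also suffices.

Let $\ell\ge 2$. Replace $x$ by $x+z$ and average over $z\in\fp^{\lceil\ell/2\rceil}/\fp^{\ell}$. Since $(x+z)^{k}\equiv x^{k}+kx^{k-1}z\pmod{\fp^{\ell}}$, only the $x$ with $kx^{k-1}\in\fp^{\lfloor\ell/2\rfloor}$ contribute. As $\lfloor\ell/2\rfloor\ge\ell/3$, their proportion is at most
\[
(N\fp)^{-(\ell/3-\ord_{\fp}k)/(k-1)}\le(N\fp)^{\ord_{\fp}k-\ell/(3k)}.
\]

(ii) The first bound follows from (i), because $\prod_{\fp}c_{\fp}\le k^{k^{3}d}\,k^{d}$. For the second, a change of variables gives
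\begin{equation}\label{eq:I}
I(t)=\prod_{i=1}^{d}\int_{\RR}\rho(u)\exp(2\pi\sqrt{-1}\,t_{i}u)\,du.
\end{equation}
Now integrate by parts in each factor with $|t_{i}|>1$.
\end{proof}

\begin{lem}\label{lem:approx}
If $H=H(\gamma,t)<\Lambda$, then
\[
f(\gamma+t/X^{k})=M\bigl(S(\gamma)I(t)+O(H/\Lambda)\bigr).
\]
\end{lem}

\begin{proof}
Write $\fq=\fq_{\gamma}$ and $c=\max\{1,|t|\}$. Split the sum into residue classes modulo $\fq$, and apply Poisson summation to each class. This gives
\[
f(\gamma+t/X^{k})=M\sum_{a\in\fq^{*}}\Bigl(\frac{1}{N\fq}\sum_{x\in\OO/\fq}e(\gamma x^{k}+ax)\Bigr)\int_{\RR^{d}}w(y)e(ty^{k}-aXy)\,dy.
\]
The term $a=0$ is $MS(\gamma)I(t)$. In the other terms, the factor in parentheses has absolute value at most $1$. The third derivative of $u\mapsto w(u)\exp(2\pi\sqrt{-1}\,t_{i}u^{k})$ is at most $c_{i}^{3}$ times a constant depending on $k$. Hence the integral is $\ll N(1+|a|X/c)^{-3}$. Since $V(\fq^{*},c/X)=H/\Lambda<1$, the assertion follows from Lemma \ref{lem:box}(iv).
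\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:major}]
Give $\Omega=(K/\fd^{-1})\times\RR^{d}$ the product $\mu$ of counting measure and Lebesgue measure. At most $N\fq$ classes $\gamma$ have $\fq_{\gamma}=\fq$. So \eqref{eq:zeta} gives
\begin{equation}\label{eq:heightsum}
\int_{\Omega}H^{-3}\,d\mu\le(3\zeta(2))^{d}.
\end{equation}
Since $s\ge 12k$, Lemma \ref{lem:gauss}(ii) gives $S(\gamma)^{s}\ll(N\fq_{\gamma})^{-4}$ and $(S(\gamma)I(t))^{s}\ll H(\gamma,t)^{-4}$. In particular, $\fS(\nu)$ converges absolutely. By \eqref{eq:I} and Fourier inversion,
\begin{equation}\label{eq:complete}
\int_{\Omega}(S(\gamma)I(t))^{s}\,e(-\gamma\nu-t)\,d\mu=\fS(\nu)\,\fI^{d}.
\end{equation}
Let $\Omega(Q)$ be the subset on which $H\le Q$. By \eqref{eq:heightsum}, we have $\mu(\Omega(Q))\ll Q^{3}$, and the complement of $\Omega(Q)$ contributes $O(Q^{-1})$ to \eqref{eq:complete}.

We claim that the map $(\gamma,t)\mapsto\gamma+t/X^{k}$ from $\Omega(Q)$ onto $\fM(Q)$ is injective. If $(\gamma,t)$ and $(\gamma',t')$ have the same image, then $(t-t')/X^{k}$ lies in $\fa=(\fq_{\gamma}\fq_{\gamma'}\fd)^{-1}$. Its absolute value is at most
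\[
T=2\max\{1,|t|\}\max\{1,|t'|\}/X^{k},
\]
and
\[
V(\fa,T)\le 2^{d}Q^{2}\Delta/P^{k}\le 2^{d}Q^{2}/\Lambda<1.
\]
So $t=t'$ by Lemma \ref{lem:box}(ii), and then $\gamma=\gamma'$. This proves the claim.

Since $\fd^{-1}$ has covolume $\Delta^{-1/2}$, the measure $d\alpha$ corresponds to $U^{-1}d\mu$ under this map. As $X^{k}=\nu$, we have $e(-\alpha\nu)=e(-\gamma\nu-t)$. Finally, $f(\alpha)\ll M$ and $|S(\gamma)I(t)|\le 1$, so Lemma \ref{lem:approx} gives
\[
(f(\alpha)/M)^{s}=(S(\gamma)I(t))^{s}+O(Q/\Lambda)
\]
on $\Omega(Q)$. The integral of the error term over $\Omega(Q)$ is $\ll Q^{4}/\Lambda=Q^{-1}$, as required.
\end{proof}

For the small primes, we use the following theorem of Ramanujam \cite{Ramanujam}.

\begin{thm}\label{thm:ramanujam}
Let $R$ be a complete discrete valuation ring of characteristic zero with finite residue field. Every element of the subring of $R$ generated by the $k$-th powers is a sum of at most $8k^{5}$ $k$-th powers of elements of $R$.
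\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:series}]
By multiplicativity and absolute convergence, $\fS(\nu)=\prod_{\fp}\sigma_{\fp}$, where $\sigma_{\fp}$ is the sum over the $\fp$-primary classes $\gamma$. By orthogonality,
\[
\sigma_{\fp}=\lim_{\ell\to\infty}(N\fp)^{-\ell(s-1)}\,\#\{(x_{1},\ldots,x_{s})\in(\OO/\fp^{\ell})^{s} : x_{1}^{k}+\cdots+x_{s}^{k}=\nu\}.
\]
If $\fp$ is not small, then Lemma \ref{lem:gauss}(i) gives
\[
|\sigma_{\fp}-1|\le\sum_{\ell\ge 1}(N\fp)^{-3\ell}\le(N\fp)^{-2}.
\]
By \eqref{eq:zeta}, the product of these $\sigma_{\fp}$ is at least $\zeta(2)^{-d}$.

Let $\fp$ be small, and put $\ell_{\fp}=2\ord_{\fp}k+1$. Since $\nu-1\in J_{k}$ and $s-1\ge 8k^{5}$, Theorem \ref{thm:ramanujam} gives $y_{2},\ldots,y_{s}$ in the completion $\OO_{\fp}$ with $\nu-1=y_{2}^{k}+\cdots+y_{s}^{k}$. If $x_{i}\equiv y_{i}\pmod{\fp^{\ell_{\fp}}}$ for $2\le i\le s$, then $\nu-x_{2}^{k}-\cdots-x_{s}^{k}\equiv 1\pmod{\fp^{\ell_{\fp}}}$. By Hensel's lemma, this element is a $k$-th power in $\OO_{\fp}$. Hence $\sigma_{\fp}\ge(N\fp)^{-\ell_{\fp}(s-1)}$. It remains to note that
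\[
\prod_{\fp\text{ small}}(N\fp)^{\ell_{\fp}}\le k^{2d}\prod_{p\le k^{3}}p^{d}\ll 1.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:g} and \ref{thm:sharp}}\label{sec:proofs}

For a totally positive $\nu\in\OO$, put $X=\nu^{1/k}$ and
\[
R(\nu)=\sum_{\substack{x_{1},\ldots,x_{s}\in\OO\\ x_{1}^{k}+\cdots+x_{s}^{k}=\nu}}w(x_{1}/X)\cdots w(x_{s}/X)=\int_{\TT}f(\alpha)^{s}e(-\alpha\nu)\,d\alpha.
\]
Only totally positive $x_{1},\ldots,x_{s}$ contribute to this sum.

\begin{thm}\label{thm:asymptotic}
Suppose that $\nu$ satisfies \eqref{eq:threshold}, with $C$ sufficiently large in terms of $k$ and $s$. Then, with $\Lambda=(N\nu)^{1/k}/\Delta$, we have
\[
R(\nu)=\frac{(N\nu)^{s/k-1}}{\Delta^{(s-1)/2}}\Bigl(\fS(\nu)\,\fI^{d}+O\bigl(\Lambda^{-1/(10A)}\bigr)\Bigr).
\]
\end{thm}

\begin{proof}
By \eqref{eq:threshold}, we have $\Lambda\ge C^{d/k}\Delta^{\varepsilon/k}$. So \eqref{eq:standing} holds, and the numbers $\Lambda$, $Q=\Lambda^{1/5}$ and $W=Q^{1/A}$ are large. The factor in front of the parentheses equals $M^{s}/U$. In view of Theorem \ref{thm:major}, it remains to bound the integral over $\mathfrak{m}=\TT\setminus\fM(Q)$.

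Write $s'=s-2^{k}\ge 1$. By Theorem \ref{thm:weyl}, we have $|f(\alpha)|<M/W$ on $\mathfrak{m}$. Combining this with Theorem \ref{thm:hua} for $j=k$, we get
\[
\int_{\mathfrak{m}}|f(\alpha)|^{s}\,d\alpha\ll_{\theta}M^{s-k}P^{\theta}W^{-s'}=\frac{M^{s}}{U}\,\Delta^{(k-1)/2}P^{\theta}W^{-s'}.
\]
By \eqref{eq:standing} and \eqref{eq:eps},
\[
\Delta\le\Lambda^{k/\varepsilon}=W^{5Ak/\varepsilon}=W^{s'/(2k)}.
\]
Thus $\Delta^{(k-1)/2}\le W^{s'/4}$. Also, $P=\Lambda\Delta\le W^{5A+s'}$, so we can choose $\theta$ in terms of $k$ and $s$ such that $P^{\theta}\le W^{1/4}$. The integral over $\mathfrak{m}$ is therefore $\ll W^{-1/2}M^{s}/U$. Finally, $Q^{-1}\le W^{-1/2}=\Lambda^{-1/(10A)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:series}, we have $\fS(\nu)\fI^{d}\ge c_{1}^{d}$. The error term in Theorem \ref{thm:asymptotic} is at most $c_{2}^{d}\,C^{-d/(10Ak)}$ in absolute value. Here $c_{1}$ and $c_{2}$ are positive and depend only on $k$ and $s$. Choose $C$ so large that Theorem \ref{thm:asymptotic} applies and $C^{1/(10Ak)}>c_{2}/c_{1}$. Then $R(\nu)>0$. All constants in the argument are effectively computable.
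\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:g}]
Choose $s>\max\{2^{k},8k^{5}\}$ with $k+\varepsilon\le\kappa$, and let $C$ be the constant of Theorem \ref{thm:main}. Let $\nu=x_{1}^{k}+\cdots+x_{r}^{k}$, where the $x_{i}\in\OO$ are totally positive. Then $\nu\in J_{k}$. The geometric mean is superadditive, so
\[
(N\nu)^{1/d}\ge\sum_{i=1}^{r}(Nx_{i})^{k/d}\ge r.
\]
If $r\ge C\delta^{\kappa}$, then \eqref{eq:threshold} holds, and $\nu$ is a sum of $s$ $k$-th powers of totally positive integers. Hence $g_{K}(k)\le\max\{s,C\delta^{\kappa}\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tower}]
Let $\delta_{0}$ bound the root discriminants of the subfields of finite degree. Any finite subset of $E$ lies in such a subfield $K$. So (i) follows from Theorem \ref{thm:g}.

For (ii), take $s=\max\{2^{k},8k^{5}\}+1$ in Theorem \ref{thm:main}, and let $m$ be a multiple of $k!$ with $m\ge C\delta_{0}^{k+\varepsilon}$. Let $\nu\in m\OO_{E}$ be totally positive, and put $K=\QQ(\nu)$. Then $\nu\in k!\,\OO\subseteq J_{k}$ and $N\nu\ge m^{d}\ge C^{d}\Delta^{k+\varepsilon}$. Now apply Theorem \ref{thm:main}.
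\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) Fix a totally real field $F$ of degree $d/2$. Let $p\equiv 1\pmod 4$ be a prime not dividing its discriminant $\Delta_{F}$, and put $K=F(\sqrt{p})$. Then
\[
\OO=\OO_{F}\bigl[(1+\sqrt{p})/2\bigr],\qquad\Delta=\Delta_{F}^{2}\,p^{d/2}.
\]
Let $x\in\OO\setminus F$ be totally positive, and let $\bar{x}$ be its conjugate over $F$. Then $x-\bar{x}=y\sqrt{p}$ with $0\ne y\in\OO_{F}$. Some conjugate of $y$ has absolute value at least $1$, so some conjugate of $x$ exceeds $\sqrt{p}$.

Put $\nu=\lfloor p^{k/2}/2\rfloor+k!\sqrt{p}\in J_{k}$. For all sufficiently large $p$, the conjugates of $\nu$ lie between $p^{k/2}/4$ and $p^{k/2}$. If $\nu$ were a sum of $k$-th powers of totally positive integers, then all of these integers would lie in $F$. This is impossible, as $\nu\notin F$. Finally, $N\nu\ge 4^{-d}p^{kd/2}=4^{-d}\Delta_{F}^{-2k}\Delta^{k}$.

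(ii) Let $d\ge 2k$ be a power of $2$, and let $\omega$ be a primitive $4d$-th root of unity. Put $\tau_{j}=\omega^{j}+\omega^{-j}$ and $K=\QQ(\tau_{1})$. Then $K$ is totally real of degree $d$, with integral basis $1,\tau_{1},\ldots,\tau_{d-1}$. This basis is orthogonal for the trace form, with $\Tr 1=d$ and $\Tr\tau_{j}^{2}=2d$. Hence $d\le\delta\le 2d$.

For $1\le j<d/k$, the integer $2+\tau_{j}$ is totally positive. Its $k$-th power is $\tau_{kj}$ plus a combination of earlier basis elements, so these $k$-th powers are linearly independent. There are at least $d/(2k)$ of them. Their subset sums therefore give at least $2^{d/(2k)}$ distinct integers $\nu$, each with $\Tr\nu\le 4^{k}d^{2}$.

Let $g=g_{K}(k)$. We may assume that $g\le d$. Write each of these $\nu$ as $x_{1}^{k}+\cdots+x_{g}^{k}$, with every $x_{i}\in\OO$ zero or totally positive. Let $a\in\ZZ^{gd}$ list the coordinates of $x_{1},\ldots,x_{g}$ in the above basis. By H\"older's inequality, the sum of the squares of the entries of $a$ is at most
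\[
\frac{1}{d}\sum_{i=1}^{g}\Tr x_{i}^{2}\le\frac{1}{d}\,(gd)^{1-2/k}(4^{k}d^{2})^{2/k}=16\,g^{1-2/k}d^{2/k}=:B.
\]
Thus $a$ is a sum of at most $B$ signed unit vectors, and there are at most $(2gd+1)^{B}$ possibilities for it. Since $a$ determines $\nu$, we get $2^{d/(2k)}\le(3d^{2})^{B}$. That is,
\[
\Bigl(\frac{g}{d}\Bigr)^{1-2/k}\ge\frac{\log 2}{32k\log(3d^{2})}.
\]
As $k/(k-2)\le 3$ and $d\le\delta\le 2d$, the assertion follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Birch61} B. J. Birch, \emph{Waring's problem in algebraic number fields}, Proc. Cambridge Philos. Soc. \textbf{57} (1961), 449--459.

\bibitem{Birch64} B. J. Birch, \emph{Waring's problem for $p$-adic number fields}, Acta Arith. \textbf{9} (1964), 169--176.

\bibitem{Davidson99} M. Davidson, \emph{On Waring's problem in number fields}, J. London Math. Soc. (2) \textbf{59} (1999), 435--447.

\bibitem{Davidson26} M. Davidson, \emph{Efficient differencing and linear bounds in the Waring--Siegel problem}, preprint (2026), arXiv:2611.38310.

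\bibitem{GeerSchoof} G. van der Geer and R. Schoof, \emph{Effectivity of Arakelov divisors and the theta divisor of a number field}, Selecta Math. (N.S.) \textbf{6} (2000), 377--398.

\bibitem{GS} E. S. Golod and I. R. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 261--272.

\bibitem{GreenTao} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2) \textbf{175} (2012), 465--540.

\bibitem{Groenewegen} R. P. Groenewegen, \emph{An arithmetic analogue of Clifford's theorem}, J. Th\'eor. Nombres Bordeaux \textbf{13} (2001), 143--156.

\bibitem{Hilbert} D. Hilbert, \emph{Beweis f\"ur die Darstellbarkeit der ganzen Zahlen durch eine feste Anzahl $n$-ter Potenzen (Waringsches Problem)}, Math. Ann. \textbf{67} (1909), 281--300.

\bibitem{KY21} V. Kala and P. Yatsyna, \emph{Lifting problem for universal quadratic forms}, Adv. Math. \textbf{377} (2021), 107497.

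\bibitem{KY23} V. Kala and P. Yatsyna, \emph{On Kitaoka's conjecture and lifting problem for universal quadratic forms}, Bull. Lond. Math. Soc. \textbf{55} (2023), 854--864.

\bibitem{Martinet} J. Martinet, \emph{Tours de corps de classes et estimations de discriminants}, Invent. Math. \textbf{44} (1978), 65--73.

\bibitem{Ramanujam} C. P. Ramanujam, \emph{Sums of $m$-th powers in $p$-adic rings}, Mathematika \textbf{10} (1963), 137--146.

\bibitem{Scharlau} R. Scharlau, \emph{On the Pythagoras number of orders in totally real number fields}, J. Reine Angew. Math. \textbf{316} (1980), 208--210.

\bibitem{Siegel44} C. L. Siegel, \emph{Generalization of Waring's problem to algebraic number fields}, Amer. J. Math. \textbf{66} (1944), 122--136.

\bibitem{Siegel45} C. L. Siegel, \emph{Sums of $m$th powers of algebraic integers}, Ann. of Math. (2) \textbf{46} (1945), 313--339.

\bibitem{Tatuzawa} T. Tatuzawa, \emph{On the Waring problem in an algebraic number field}, J. Math. Soc. Japan \textbf{10} (1958), 322--341.

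\bibitem{Vaughan} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge Tracts in Mathematics \textbf{125}, Cambridge University Press, 1997.

\bibitem{Wooley} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. (3) \textbf{118} (2019), 942--1016.

\end{thebibliography}

\end{document}
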